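\documentclass[12pt]{amsart}
\usepackage{geometry,amssymb,amsmath,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\ZZ{\mathbb Z}
\newcommand\NN{\mathbb N}
\newcommand\PP{\mathbb P}
\newcommand\EE{\mathbb E}
\newcommand\LL{\mathbb L}
\newcommand\sP{\mathcal P}
\newcommand\om{\omega}
\newcommand\si{\sigma}
\newcommand\oo{\infty}
\newcommand\wh{\widehat}
\newcounter{mycount}
\newenvironment{letlist}{\begin{list}{\rm(\alph{mycount})}%
 {\usecounter{mycount}\labelwidth=1cm\itemsep 0pt}}{\end{list}}

\title{Self-avoiding walks and the ratio limit problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

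\begin{document}

\begin{abstract}
Let $\si_n$ be the number of $n$-step self-avoiding walks from the origin of
$\ZZ^d$, and let $\mu$ be the connective constant. Kesten proved in 1963 that
$\si_{n+2}/\si_n\to\mu^2$. The corresponding statement for $\si_{n+1}/\si_n$ has
remained open below five dimensions.

It is proved here, for every $d\ge3$, that $\si_{n+1}/\si_n\to\mu$ outside a set of
lengths that carries a vanishing proportion of the weights $\si_n\mu^{-n}$.
In particular, there is no persistent oscillation between even and odd lengths.
Two geometrical results are proved on the way. The critical walk of length at most $N$
is unlikely to return near its starting point at a late time, uniformly in $N$, and each of
its local limits has infinitely many cut times.
\end{abstract}

\maketitle
\tableofcontents

\part{Background, and summary of results}

\section{Introduction}

\subsection{Background}

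The number $\si_n$ of $n$-step self-avoiding walks (SAWs) from a vertex of an infinite
transitive graph satisfies $\si_n^{1/n}\to\mu$, where $\mu$ is the \emph{connective
constant}. Grimmett and Li \cite{GL} studied how $\mu$ reflects the geometry of the graph,
and which graphs have the height functions needed for bridge arguments. The
present paper concerns the manner in which $\si_n$ approaches its exponential rate on the
hypercubic lattice $\ZZ^d$. The \emph{ratio conjecture} asserts that
\begin{equation}\label{conj}
\si_{n+1}/\si_n\to\mu .
\end{equation}

Kesten \cite{K63} deduced from his pattern theorem that $\si_{n+2}/\si_n\to\mu^2$; see
\cite[Chap.\ 7]{MS}, and \cite{G26} for a recent account of patterns. On a bipartite graph,
a local change in the interior of a walk alters its length by an even number, so his
method cannot compare even lengths with odd ones. One-step ratio theorems are known for bridges
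\cite[Sect.\ 7.3]{MS} and for half-space walks \cite{LSW}, both of which have a renewal
structure. Hara and Slade \cite{HS} proved \eqref{conj} for $d\ge5$ by the lace expansion.
For $d=2,3,4$, it has apparently not been known even that $\mu$ is a limit point of
$\si_{n+1}/\si_n$.

We assume throughout that $d\ge 3$, and write $a_n=\si_n\mu^{-n}$. The cases of interest
are $d=3,4$.

\subsection{Ratios}

\begin{letlist}
\item (Theorem \ref{thm:main}) The main result is that
\[
\sum_{n\le N}|a_{n+1}-a_n|=o\Bigl(\,\sum_{n\le N}a_n\Bigr),\qquad N\to\oo .
\]
\item (Corollary \ref{cor}) Hence \eqref{conj} holds off an exceptional set of
negligible weight, and it holds in full if $\si_{2n+1}/\si_{2n}$ converges to any limit at all.
The generating function $\chi(z)=\sum_n\si_nz^n$ satisfies $\chi(-z)=o(\chi(z))$ as
$z\uparrow1/\mu$.
\end{letlist}

These results fall short of the full conjecture in two respects: the exceptional set is
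not shown to be finite, and the square lattice is not covered.

\subsection{Returns and cut times}

Let $\PP_N$ be the law on SAWs from the origin, of length at most $N$, under which an
$n$-step walk has probability proportional to $\mu^{-n}$.

\begin{letlist}
\item (Theorem \ref{thm:ret}) The $\PP_N$-probability of visiting a given neighbourhood of
the origin after time $T$ is polynomially small in $T$, uniformly in $N$.
\item (Theorem \ref{thm:cut}) Under any weak limit of the $\PP_N$, there are almost surely
infinitely many times at which the past and the future of the walk are adjacent only
through the step that joins them.
\end{letlist}

The closest earlier work on (a) is that of Duminil-Copin, Glazman, Hammond, and Manolescu
\cite{DGHM}. They proved that the \emph{endpoint} of a SAW is delocalized, and they
bounded the probability that it is adjacent to the origin. The polygon estimate used for (a)
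follows the joining method of Madras \cite{M95} and Hammond \cite{H18}.

Here is the outline of the argument. At a cut time one may insert a single step and translate the
whole future, thereby changing the parity of the length. If cut times were absent, the
self-contacts of the walk would form an infinite overlapping chain, which is a lace in the sense
of Brydges and Spencer \cite{BS}. By switching strands along this lace, one may split the
walk into a long loop and a tail. A lace with few links yields a late return to the origin,
contrary to (a). A lace with many contacts per link yields a loop that touches the tail
too often. In the remaining case, a cut time can be created at small cost.

Notation is fixed in Section \ref{sec:not}, and local surgery is described in Section
\ref{sec:surg}. Returns are treated in Section \ref{sec:ret}, and ratios in Section
\ref{sec:ratio}. The two longest proofs are in Sections \ref{sec:pfcut} and
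\ref{sec:pfrep}.

\section{Walks, polygons, and weights}\label{sec:not}

Let $e_1,\dots,e_d$ be the unit vectors. Distances are measured in the $\ell^1$ norm
$|\cdot|$. We write $B(x,r)$ for a closed ball, and $Y^r$ for the set of vertices within
distance $r$ of a set $Y$.

A \emph{walk} $\pi$ is a sequence of successively adjacent vertices. Its length is $|\pi|$,
and $\pi[s,t]$ is its portion between times $s$ and $t$. A vertex visited more than once is a
\emph{multiple point}. A \emph{polygon} is a cycle of $\ZZ^d$, and $p_n$ is the number of
polygons of length $n$ up to translation. The \emph{weight} of a walk or polygon is
$w(\pi)=\mu^{-|\pi|}$, and the weight of a family is the sum of the weights of its members.

Two configurations \emph{agree off} $Y$ if they use the same edges among those having an endpoint
outside $Y$. At most $2^{d|Y|}$ edge-sets agree off $Y$ with a given one, and their sizes differ
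from it by at most $d|Y|$. This will be used without comment.

The letters $c$, $C$ denote positive constants that may change from line to line. They depend
only on $d$ and on radii that have been fixed. We need two facts about SAWs, due
respectively to Hammersley and Welsh \cite{HW} and to Kesten \cite{K63}:
\begin{equation}\label{eq:known}
1\le a_n\le e^{C\sqrt n},\qquad\qquad a_{n+2}/a_n\to1 .
\end{equation}
Since $\si_{n+1}\le2d\si_n$, it follows that $a_{n+1}/a_n$ is bounded away from $0$ and
$\oo$. It follows also that $A_N:=\sum_{n\le N}a_n$ satisfies $A_N\to\oo$ and $a_N/A_N\to0$.

\section{Local surgery}\label{sec:surg}

Local modification of a SAW is delicate where the walk is densely packed (see the
discussion in \cite[Sect.\ 1.3]{DGHM}). All our modifications rest on the next lemma, which
is proved in Section \ref{sec:pfrep}.

\begin{lemma}\label{lem:rep}
There exists an integer $R=R(d)$ with the following property. Let $\pi$ be a finite walk, and $Z$ its
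set of multiple points. Let at most four vertices of $\pi$ be marked, including its
endpoints, and suppose that none lies in $Z^R$. There is a SAW $\wh\pi$ that has the same
endpoints, visits the marked vertices in the same order, agrees with $\pi$ off $Z^R$,
and satisfies $\pi\subseteq\wh\pi^R$.
\end{lemma}

We call $\wh\pi$ a \emph{repair} of $\pi$. An infinite walk with only finitely many repeated
visits may be repaired by applying the lemma to a long initial segment. A closed walk having an
edge disjoint from $Z^R$ may be repaired to a polygon, by removing and then restoring this edge.

For an integer $D\ge1$, let $D^+=d(D+R+3)+2R$.

\begin{lemma}\label{lem:pic}\leavevmode
\begin{letlist}
\item Let $\pi$ be a finite SAW or a polygon that meets $B(x,D)$, is not contained in $B(x,D^+)$, and
has no endpoint in $B(x,D^+)$. Then $\pi$ agrees off $B(x,D^+)$ with a SAW having the same
endpoints (respectively, a polygon) that passes through $x$.
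\item Let $\pi$ be a walk from $0$ that is either finite and self-avoiding, or infinite
with finitely many repeated visits. Let $Z$ be its set of multiple points, and
$Y=Z^R\cup B(0,D^+)$. There is a SAW $\wh\pi$ from $0$ that agrees with $\pi$ off $Y$ and passes
within distance $D^+$ of every vertex of $\pi$. If $\pi$ visits a vertex $b\notin Y$ and later
visits $B(0,D)$, then $\wh\pi$ may be chosen to visit $e_1$ after $b$.
\end{letlist}
\end{lemma}

\begin{proof}
Take $x=0$. Let $s=D+R+3$, and let $\partial\Lambda$ be the (connected) set of boundary
vertices of $\Lambda=[-s,s]^d$. Note that $\Lambda^{2R}\subseteq B(0,D^+)$.

(a) Re-route along $\partial\Lambda$ each passage of $\pi$ through the interior of $\Lambda$.
At one visit to $\partial\Lambda$, insert a detour that runs along $\partial\Lambda$, crosses
$\Lambda$ on a straight line through $0$, and returns along $\partial\Lambda$. All multiple
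points lie in $\partial\Lambda$, and we repair the result.

(b) We may assume that $\pi$ leaves $B(0,D^+)$. Re-route as above, beginning the walk with the
segment from $0$ to $-se_1$. For the last claim, insert the detour after $b$, using the line
through $e_1$ parallel to $e_2$. If $\pi$ ends in $\Lambda^R$, truncate it or prolong it by a
geodesic so that it ends in $\partial\Lambda$, and continue along $\partial\Lambda$ to $se_1$ and
straight to $2e_1$. The new multiple points lie in $\Lambda^R$ but not in the interior of
$\Lambda$. Repair the result, with the endpoints, $b$, and $e_1$ marked.
\end{proof}

The next lemma, proved in the manner of Kesten's pattern theorem, states that it is costly to pass
near a set many times without hitting it.

\begin{lemma}\label{lem:con}
Fix $r\ge1$, and let $\Xi\subseteq\ZZ^d$. Let $\sP$ be a family of SAWs (respectively, polygons) of
length at most $t$ lying in $B(0,t)$. Suppose that each has at least $k$ vertices in $\Xi^r$, and at most
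$m$ in $\Xi$. Then
\[
w(\sP)\le C\,2^me^{-ck}\,w(\sP^+),
\]
where $\sP^+$ is the family of all SAWs (respectively, polygons) of length at most $Ct$ lying in
$B(0,Ct)$.
\end{lemma}

\begin{proof}
We may assume that $k$ is large. Split $\Xi$ into classes modulo $3r^+\ZZ^d$. At the price of a constant
factor, we may assume that there is one class $\Xi_0$ such that each $\pi\in\sP$ passes
within distance $r$ of at least $ck$ of its points. At least $ck-m-2$ of these are not on $\pi$ and
are further than $r^+$ from its endpoints.

For each subset $S$ of the latter points, apply Lemma \ref{lem:pic}(a) at every point of $S$. This gives
$\pi_S\in\sP^+$ with $\pi_S\cap\Xi_0=(\pi\cap\Xi_0)\cup S$. Given $\pi_S$ and $S$, the possible
$\pi$ have total weight at most $C_0^{|S|}w(\pi_S)$, for some $C_0\ge1$. Since $S$ is a subset of
$\pi_S\cap\Xi_0$,
\[
\sum_{\pi\in\sP}\sum_S w(\pi)\,C_0^{-|S|}\,2^{-m-|S|}\le w(\sP^+).
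\]
The left side is at least $2^{-m}(1+1/(2C_0))^{ck-m-2}w(\sP)$. This proves the claim when
$m\le ck/2$. Otherwise the claim is trivial, after a reduction of $c$.
\end{proof}

\part{Results for returns and ratios}

\section{Polygons and late returns}\label{sec:ret}

\begin{proposition}\label{prop:poly}
We have that $\sum_{t\le n<2t}p_n\mu^{-n}\le Ct^{-1/6}$ for $t\ge1$.
\end{proposition}

\begin{proof}
Let $t$ be large, and call the lexicographically greatest vertex of a set its \emph{top}. By
the Loomis--Whitney inequality, a polygon with length in $[t,2t)$ has a projection along some axis
with at least $t^{(d-1)/d}\ge t^{2/3}$ points. By symmetry it suffices to bound $w(\sP)$, where
$\sP$ is the set of translation classes for which this holds with the first axis.

Let $Q$ be a polygon with top $0$ and length at least $10t$. Place $P\in\sP$ far to the right so
that it meets the first axis, and slide it in direction $-e_1$ until it is first adjacent to
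$Q$. This gives at least $t^{2/3}$ distinct placements. In each, $P$ lies in $B(0,Ct)$, is disjoint
from $Q$, and contains the top $x$ of $P\cup Q$.

Let $y\in P$ be adjacent to $Q$. Join $P$ to $Q$ by an edge at $y$, traversed twice, and repair the
resulting closed walk. If $x$ is lost in the repair, restore it by Lemma \ref{lem:pic}(a). We obtain a
polygon $S\ni x$, of length at least $10t$, that agrees with $P\cup Q$ off $B=B(y,r_0)$ for a
constant $r_0$.

Call a placed polygon $P$ \emph{bad} if it has a sub-path $\alpha$ with more than $C_1\sqrt t$
vertices within distance $2r_0$ of $(P\setminus\alpha)\cup Q$. Fix $P\setminus\alpha$, apply Lemma
\ref{lem:con} to $\alpha$, and use \eqref{eq:known}. For given $Q$, the bad polygons are found to have weight
at most $t^Ce^{C\sqrt t-cC_1\sqrt t}$. We choose $C_1$ so that this is at most $1$.

We claim that, up to translation, each $S$ arises from at most $C\sqrt t$ pairs $(P,Q)$ with $P$ not
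bad. It suffices to locate $y$. If the top of $S$ lies in $B$, there are $C$ choices. Otherwise the top
is $x$. Follow $S$ from $x$ in both directions until $B$ is reached. This traces sub-paths $\alpha$,
$\alpha'$ of $P$, with lengths $i_0$, $i_0'$ say. List, in increasing order of $i+i'$, the pairs
$i,i'\ge1$ such that the vertices reached after $i$ and $i'$ steps in the two directions are
within distance $2r_0$. Consider a listed pair with $i+i'\le i_0+i_0'$ and, say, $i\le i_0$. Its
first vertex is on $\alpha$. Since $|S|\ge10t$, its second is not, and so lies in
$B\cup(P\setminus\alpha)\cup Q$. Thus $(i_0,i_0')$ is among the first $C\sqrt t$ pairs, and the claim follows.

Let $1/(2\mu)\le z<1/\mu$ and $\Pi=\sum_{n\ge10t}p_nz^n\in(0,\oo)$. We have shown that
\[
\Pi\cdot\Bigl(t^{2/3}\sum_{P\in\sP}z^{|P|}-1\Bigr)\le C\sqrt t\;\Pi .
\]
Divide by $\Pi$, and let $z\uparrow1/\mu$.
\end{proof}

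Recall that $\PP_N(\om)=w(\om)/A_N$ for SAWs $\om$ from $0$ with $|\om|\le N$.

\begin{theorem}\label{thm:ret}
For $N,T,D\ge1$,
\begin{align}
\PP_N(\om_t=e_1\text{ for some }t\ge T)&\le CT^{-1/12},\label{eq:tad}\\
\PP_N(|\om_t|\le D\text{ for some }t\ge T)&\le C(D)\,T^{-1/(12d)}.\label{eq:ret}
\end{align}
\end{theorem}

\begin{proof}
We may assume that $T$ is large. Let $\pi$ range over the SAWs from $0$ to $e_1$ with length in
$[T,2T)$. Each closes to a polygon, so $\sum_\pi w(\pi)\le CT^{5/6}$ by Proposition
\ref{prop:poly}. Let $H(\pi)$ be the weight of the continuations $\eta$ for which $\pi\eta$ is a SAW of
length at most $N$.

Take two continuations $\eta$, $\eta'$ of $\pi$, and $0\le k<|\pi|$. Define two SAWs from
$\pi_k$, each of length at most $N$. The first follows $\pi$ forwards to $e_1$, and then follows
$\eta$. The second follows $\pi$ backwards to $0$, steps to $e_1$, and follows $\eta'$. After time
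$0$, the first walk first meets the second at $e_1$. Hence the pair, even up to translation,
determines $(\pi,k,\eta,\eta')$, and therefore
\[
T\sum_\pi w(\pi)H(\pi)^2\le\mu A_N^2 .
\]
By the Cauchy--Schwarz inequality, $\sum_\pi w(\pi)H(\pi)\le CT^{5/12-1/2}A_N$. Summation over
dyadic scales gives \eqref{eq:tad}.

On the event in \eqref{eq:ret}, the walk visits some $b$ with $|b|\ge cT^{1/d}$ and later visits
$B(0,D)$. Lemma \ref{lem:pic}(b) turns it, by a bounded modification, into a SAW that visits $e_1$
after time $|b|$. Now use \eqref{eq:tad} and $A_{N+C}\le C'A_N$.
\end{proof}

For a walk of length $n$, set $X=\log(a_{n+1}/a_n)$. This random variable is bounded. Regard
walks as sequences of steps, with the product topology, and let $\nu$ be \emph{any}
subsequential weak limit of the law of $(\om,X)$ under $\PP_N$. Under $\nu$, the walk $\om$ is
infinite and self-avoiding, and \eqref{eq:tad} continues to hold. We write $\EE$ for expectation
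under $\nu$.

\begin{lemma}\label{lem:nu}\leavevmode
\begin{letlist}
\item $\EE(Xe^X)=-\EE X$.
\item Let $\gamma$, $\gamma'$ be finite SAWs from $0$, and $k=|\gamma'|-|\gamma|$. Let $\theta$
replace the initial steps $\gamma$ by $\gamma'$, keep the later steps, and multiply $X$ by
$(-1)^k$. If $A$ is an event on which $\om$ begins with $\gamma$ and $\theta\om$ is
self-avoiding, then $\nu(\theta A)=\mu^{-k}\nu(A)$.
\end{letlist}
\end{lemma}

\begin{proof}
Write $X_n=\log(a_{n+1}/a_n)$. By \eqref{eq:known}, $X_{n+1}=-X_n+o(1)$, and the lengths within a
bounded distance of $0$ or $N$ have $\PP_N$-probability $o(1)$. Part (a) follows since
$a_ne^{X_n}=a_{n+1}$.

For the same reasons, the identity in (b), tested against a continuous function, holds under $\PP_N$
up to $o(1)$. By \eqref{eq:ret}, the domains of $\theta$ and $\theta^{-1}$ are approximated by
cylinder events uniformly in $N$. We may therefore pass to the limit.
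\end{proof}

We shall use (b) in the following form. Suppose that to each $\om$ in an event $A$ are assigned, measurably, at least
$k$ infinite SAWs $\eta$ from $0$, each lying in an event $A'$ and differing from $\om$ in
finitely many edges. Write $|\om|-|\eta|$ for the difference of their edge-counts. Then
\begin{equation}\label{eq:mt}
k\,\nu(A)\le\nu(A')\,\sup_\eta\sum_{\om\mapsto\eta}\mu^{-(|\om|-|\eta|)},
\end{equation}
where assignments are counted with multiplicity.

\section{Cut times and the ratio limit}\label{sec:ratio}

\begin{definition}
A time $u$ is a \emph{cut time} of an infinite SAW $\om$ if the three steps of $\om[u-1,u+2]$ are
$e_2,e_1,e_2$, and $\om_u,\om_{u+1}$ is the only pair of adjacent vertices with one in
$\om[0,u]$ and the other in $\om[u+1,\oo)$.
\end{definition}

\begin{theorem}\label{thm:cut}
Under $\nu$, there are almost surely infinitely many cut times.
\end{theorem}

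The proof is in Section \ref{sec:pfcut}. We deduce the main result from it.

\begin{theorem}\label{thm:main}
For $d\ge3$, we have that $\sum_{n\le N}|a_{n+1}-a_n|=o(A_N)$ as $N\to\oo$.
\end{theorem}

The insertion of a step at the first cut time after $T$ might be a highly many-to-one operation. We
choose the place of insertion instead by successive trials, as one does for the regeneration times
of a random walk in a random environment \cite{SZ}.

\begin{proof}
Call $u$ a \emph{site} if the steps of $\om[u-1,\oo)$ begin with either $e_2,e_1,e_2$ or
$e_2,e_1,e_1,e_2$. To \emph{toggle} the site is to exchange these two words. This keeps
$\om[0,u+1]$ and translates the later part of the walk by $\pm e_1$. Let $f(u)>u$ be the least time $t$
in this later part such that the translate of $\om_t$ lies in $\om[0,u+1]$. Thus $f(u)=\oo$ if and only if the
toggled walk is self-avoiding.

Fix $T$. Let $u_1$ be the first site at or after $T$ and, if $f(u_k)<\oo$, let $u_{k+1}$ be the first
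site at or after $f(u_k)$. Suppose $v\ge T$ is a cut time. Then $v$ is a site with $f(v)=\oo$.
A site $u<v$ has either $f(u)\le v$ or $f(u)=\oo$, since otherwise some vertex after time $v$ would be
adjacent to $\om[0,u+1]\subseteq\om[0,v-1]$. By Theorem \ref{thm:cut}, the sequence
therefore terminates almost surely, at a site $u$ with $f(u)=\oo$. Let $\Theta\om$ be obtained by
toggling $u$.

The sites before $u$, and the values $f(u_k)\le u$ of the failed trials, are determined by
$\om[0,u]$. Hence the procedure selects the same $u$ in $\Theta\om$, and $\Theta$ is an involution.
It preserves $\om[0,T]$. On each of countably many pieces it has the form of Lemma
\ref{lem:nu}(b), with $k=\pm1$. It follows that $\Theta$ changes $\nu$ by a factor at most $\mu$, and that
$\phi:=\EE(X\mid\om)$ satisfies $\phi\circ\Theta=-\phi$ almost surely. With
$\phi_T=\EE(X\mid\om[0,T])$,
\[
2\,\EE|\phi|\le\EE|\phi-\phi_T|+\EE\bigl|(\phi-\phi_T)\circ\Theta\bigr|
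\le(1+\mu)\,\EE|\phi-\phi_T| .
\]
The right side tends to $0$ as $T\to\oo$, by martingale convergence. Thus $\EE X=0$.

By Lemma \ref{lem:nu}(a), $\EE\bigl(X(e^X-1)\bigr)=0$, whence $X=0$ almost surely. This holds for every
subsequential limit $\nu$. Therefore the $\PP_N$-mean of $|e^X-1|$ tends to $0$, which is the claim.
\end{proof}

\begin{corollary}\label{cor}
Let $d\ge3$.
\begin{letlist}
\item There is a set $E\subseteq\NN$, with $\sum_{n\in E,\,n\le N}a_n=o(A_N)$, such that
$\si_{n+1}/\si_n\to\mu$ as $n\to\oo$ outside $E$.
\item If $\si_{2n+1}/\si_{2n}$ converges, then \eqref{conj} holds.
\item If $a_m\le Ca_n$ whenever $m\le n$, then $E$ has natural density $0$.
\item $\chi(-z)=o(\chi(z))$ as $z\uparrow1/\mu$.
\end{letlist}
\end{corollary}

\begin{proof}
Part (a) follows by Markov's inequality and a diagonal argument. By (a) and \eqref{eq:known}, $\mu$ is a
limit point of $\si_{2n+1}/\si_{2n}$, and (b) follows. For (c), sum by parts against the non-increasing
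sequence $1/\max_{m\le n}a_m$. For (d), set $x=\mu z$, and note that
$(1+x)|\chi(-z)|\le1+\sum_n|a_{n+1}-a_n|x^n$.
\end{proof}

\begin{remark}
Averaging over all lengths up to $N$ is essential to the proof of Theorem \ref{thm:ret}, since the
lengths of the two walks constructed there vary with $k$. We ask whether \eqref{eq:ret} holds for the
uniform measure on $n$-step SAWs.
\end{remark}

\part{Remaining proofs}

\section{Proof of Theorem \ref{thm:cut}}\label{sec:pfcut}

Let $D_0$ be the value of $D^+$ for $D=1$, and fix the constants
\[
q_m=D_0+(m+1)R\quad(0\le m\le3),\qquad h=100(R+d),\qquad r_1=10dh,
\]
and $r=100(q_3+r_1)$.

\subsection{The lace}

Let $\om$ be an infinite SAW from $0$. Set $\tau_0=0$ and, for $i\ge1$, let $\tau_i>\tau_{i-1}$ be the
last time at which $\om$ is within distance $r$ of $\om[0,\tau_{i-1}]$. Write $x_i=\om_{\tau_i}$, so
that $x_i$ is at distance exactly $r$ from $\om[0,\tau_{i-1}]$. Let $\rho_i$ be the first time with
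$|\om_{\rho_i}-x_i|\le r$. Then $\rho_1=0$, and $\tau_{i-2}<\rho_i\le\tau_{i-1}$ for $i\ge2$.

Call $(\tau_{i-1},\tau_i]$ \emph{block} $i$, and $\{0\}$ block $0$. Two times whose vertices
are within distance $r$ lie in the same or in consecutive blocks.

For $q\le q_3$, the \emph{zone} $U_i(q)$ is the $q$-neighbourhood of a geodesic, chosen by some fixed
rule, from $\om_{\rho_i}$ to $x_i$. It is connected and lies in $B(x_i,2r)$. Each of its points is
within distance $r$ of an end of the geodesic, so it is visited only during blocks $i-2,\dots,i+1$.

For given $j\ge2$, let $U(q)=\bigcup_{i\le j}U_i(q)$, and let $N_j(q)$ be the number of pairs $s<t$ such that
\[
|\om_s-\om_t|\le12r\quad\text{and}\quad\om[s,t]\cap U(q)\ne\varnothing .
\]
We call these pairs \emph{contacts}. Note that $N_j(q)$ is non-decreasing in $q$, and that
$N_j(q)\le C\tau_{j+1}$.

\begin{proposition}\label{prop:few}
Almost surely under $\nu$, $N_j(q_0)\le Cj\log\log j$ for all large $j$.
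\end{proposition}

Two deterministic lemmas are needed for the proof.

\subsection{Recovering a walk after re-routing}

A \emph{$q$-re-routing} of $\om$ is a pair $(\eta,P)$, where $\eta$ is an infinite SAW from $0$ and
$P$ is a polygon or is empty, such that: $\eta\cup P$ agrees with $\om$ off $U(q)$;
$\eta\cap P\subseteq U(q)$; and each of $x_1,\dots,x_j$ is within distance $r$ of $\eta\cup P$.

\begin{lemma}\label{lem:dec}
Let $v\ge2$. A given pair $(\eta,P)$ is a $q$-re-routing of at most $(Cv)^j$ walks $\om$ with
$N_j(q)\le vj$.
\end{lemma}

\begin{proof}
We suppress $q$, and encode the zones by examining a growing list of candidate vertices, each once
only. The initial list is $B(0,r)$, which contains $x_1$. For each candidate, record whether it is
one of $x_1,\dots,x_j$. If so, record the shape of its zone, which is then \emph{found}. Let $U'$ be
the union of the zones found so far, and call the components of $\eta\setminus U'$ and of
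$P\setminus U'$ \emph{segments}. After each find, append to the list, in a fixed order, all vertices within distance $6r$
of the newly found $x_i$, and all those within distance $6r$ of two different segments.

\emph{The list has length at most $Cvj$.} Take two vertices outside $U$ that lie on different
segments. Both are on $\om$. The portion of $\om$ between them meets $U$, since otherwise it would lie in a
single segment. Hence every candidate is within distance $6r$ of either $U$ or a vertex of a contact.

\emph{Every zone is found.} Suppose that the process stops with some zones missing. Each missing zone $U_l$ is at distance at least
$2r$ from $U'$. There is exactly one segment $\Sigma_l$ within distance $6r$ of $x_l$, and it passes
within distance $r$ of $x_l$. If two missing zones meet or are adjacent, their points $x_l$ are within
distance $4r+1$, and so they have the same segment.

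Label each vertex of $\om\setminus U'$ by $\Sigma_l$ if it lies in the missing zone $U_l$, and otherwise by
the segment containing it. Consecutive vertices have equal labels, so the label is constant on each maximal
sub-path of $\om$ that avoids $U'$.

Let $l\ge2$ be the least missing index. The vertices $\om_{\rho_l}$ and $\om_{\tau_l}$ both have label
$\Sigma_l$. They lie on different such sub-paths, since $\rho_l\le\tau_{l-1}<\tau_l$ and
$x_{l-1}\in U'$. Since $0\in U'$, at least three edges of $\om$ join these two sub-paths to $U'$. The
outer endpoint of such an edge is adjacent to $U'$, and hence lies outside $U$. Each of these edges therefore continues the
segment $\Sigma_l$ into $U'$. This is impossible, because a segment has at most two ends.

The record thus consists of a binary string of length at most $Cvj$ with $j$ ones, together with $j$ shapes. There are at
most $(Cv)^j$ records. Each determines $U$, and leaves at most $C^j$ choices for $\om$.
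\end{proof}

\subsection{Splitting a walk into a loop and a tail}

Fix $j$ and $q$. Let $\tau^*\in[\tau_j,\tau_{j+1}]$ be the time of the last visit to $U=U(q)$, and note that
$\om_{\tau^*}\in U_j$. Cut $\om[0,\tau^*]$ into \emph{arcs}, regarded as the edges of a multigraph on
the set $\{1,\dots,j\}$ of \emph{levels}. For $2\le i\le j$,
\begin{align*}
F_i&=\om[\tau_{i-2},\rho_i]&&\text{joins level $i$ to level $\max\{i-2,1\}$},\\
B_i&=\om[\rho_i,\tau_{i-1}]&&\text{joins level $i$ to level $i-1$}.
\end{align*}
A final arc $\om[\tau_{j-1},\tau^*]$ joins level $j$ to level $j-1$. An end of an arc at level $i$ lies in
$U_i$. Taken in their order along $\om$, the arcs form a trail from level $1$ to level $j$.

Let $A$ be an arc with upper level $i$ and lower level $i'$. The whole of $A$ is called a \emph{move}
from $i$ to $i'$. Each interior vertex $y$ of $A$ lying in a zone $U_k$ provides one further move, as follows.
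\begin{itemize}
\item If $k<i$, the part of $A$ between its upper end and $y$ is a move from $i$ to $k$.
\item If $k\ge i$, the part of $A$ between $y$ and its lower end is a move from $k$ to $i'$.
\end{itemize}
In all cases, the move starts at a level at least $i$ and ends at a level below $i$. Since $|k-i|\le4$, there are at
most $C$ moves from any level, and each descends by at most $6$.

A \emph{descent} is a sequence of moves leading from level $j$ to level $1$. For each $i$, it uses (all
or part of) at most one arc with upper level $i$. Every level $i\ge2$ therefore retains an untouched arc to a lower level.
The unused arcs and parts of arcs thus form a connected multigraph, whose degrees are even.

Follow an Euler circuit of this multigraph, connecting consecutive pieces at level $i$ by a path in $U_i$.
This gives a closed walk, called the \emph{loop}. In the same way, start from $0\in U_1$, follow the descent backwards,
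and continue along $\om[\tau^*,\oo)$. This gives an infinite walk, called the \emph{tail}. The union of loop and tail agrees with $\om$ off $U$ and
contains every $x_i$. Their multiple points and common points lie in $U$, and the loop has length at most $C\tau_{j+1}$.

\begin{lemma}\label{lem:sep}
Given any set of contacts $(s,t)$ with $\om_s,\om_t\notin U$, there is a descent for which a proportion at least $c$ of
them have one vertex on the loop and the other on the tail.
\end{lemma}

\begin{proof}
Choose each move of the descent uniformly from those available. Any given level is visited with probability
at least $c$, since the descent visits either that level or one of the five above it, and may then proceed by
the arcs $B_i$. It suffices to show that each contact is separated with probability at least $c$.

Suppose $s$ and $t$ belong to the same arc, with upper level $i$. Between them is a visit to some $U_k$.
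The move provided by this visit starts from level $\max\{i,k\}$, and contains exactly one of $\om_s$, $\om_t$.

Otherwise, $s$ belongs to an arc, and $t$ either belongs to another arc or exceeds $\tau^*$. Of these one or two arcs, let
$A$ have the least upper level $i$, and suppose that the descent visits $i$. If the other arc also has upper
level $i$, the move $A$ separates the pair. If not, the fate of the other vertex is already
decided. The pair is then separated either by the move $A$, or by the choice of another whole arc at level $i$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:few}}

Write $L_j=\log\tau_j$ and $n_j(m)=2+N_j(q_m)/j$. We show first that, almost surely, for all large $j$,
\begin{align}
n_j(m)&\le C\bigl(L_{j+1}/j+\log n_j(m+1)\bigr),\qquad m=0,1,2,\label{eq:I}\\
L_j&\le Cj\min\{\log n_j(0),\,L_{j-1}\}.\label{eq:II}
\end{align}
Below, $t$ and $v$ range over $2,4,8,\dots$, and $C_2$, $C_3$ are large constants.

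\emph{Proof of \eqref{eq:I}.} Let $k=C_2(\log t+j\log v)$, and consider the event that
\[
\tau_{j+1}\le t,\qquad n_j(m+1)\le v,\qquad N_j(q_m)\ge k .
\]
At most $Cj\le k/2$ contacts have a vertex within distance $1$ of $U(q_{m+1})$. Apply Lemma
\ref{lem:sep}, with $q=q_m$, to the others. Repair the loop to a polygon $P$ by Lemma \ref{lem:rep}, and,
separately, repair the tail to a SAW $\eta$ by Lemma \ref{lem:pic}(b) with $D=1$.

The pair $(\eta,P)$ is a $q_{m+1}$-re-routing of $\om$. The polygon $P$ lies in $B(0,Ct)$ and has length at most $Ct$. It has
at least $ck$ vertices within distance $12r$ of $\eta$, and at most $Cj$ on $\eta$. By Lemma \ref{lem:con} and
Proposition \ref{prop:poly}, for given $\eta$, such polygons have total weight at most $C^jt^de^{-ck}$.
Furthermore, $|\om|-|\eta|\ge|P|-Cj$. By Lemma \ref{lem:dec} and \eqref{eq:mt}, the event has probability at most
\[
(Cv)^jt^de^{-ck}\le t^{-1}v^{-j}.
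\]
This is summable over $j$, $t$, $v$, and \eqref{eq:I} follows by the Borel--Cantelli lemma.

\emph{Proof of \eqref{eq:II}.} Let $T=v^{C_3j}$, and consider the event that $\tau_j\ge T$ and either
$n_j(0)\le v$ or $\tau_{j-1}\le v$. Take $q=0$. The descent using only the $F_i$ has no arc in common with the descent
using only the $B_i$. For one of the two, the loop therefore contains at least $T/2$ vertices of
$\om$. Among these is a vertex $b\notin U(q_0)$ with $|b|\ge cT^{1/d}$.

Form the walk that starts at $0$, goes round the loop, returns to $0$, and then follows the tail, the extra connections being made in
$U_1(0)$. By Lemma \ref{lem:pic}(b) with $D=1$, we obtain a $q_0$-re-routing $(\eta,\varnothing)$ in which $\eta$
visits $e_1$ after time $cT^{1/d}$.

By Lemma \ref{lem:dec}, a given $\eta$ arises from at most $(Cv)^j$ walks with $n_j(0)\le v$. It arises from at most
$(Cv)^{dj}$ walks with $\tau_{j-1}\le v$, since in that case $x_1,\dots,x_j\in B(0,v+r)$. By \eqref{eq:mt} and
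\eqref{eq:tad}, the event has probability at most $(Cv)^{dj}T^{-1/(12d)}\le v^{-j}$. The Borel--Cantelli lemma gives
\eqref{eq:II}.

\emph{Conclusion.} Since $n_j(3)\le C\tau_{j+1}$, \eqref{eq:I} gives $n_j(0)\le n_j(2)\le CL_{j+1}$. By both parts of
\eqref{eq:II},
\[
L_j\le Cj\log(CL_{j+1})\le Cj\log(CjL_j),
\]
whence $L_j\le Cj\log j$ for all large $j$. Therefore $n_j(2)\le Cj\log j$, and \eqref{eq:I} gives
$n_j(0)\le n_j(1)\le C\log j$. Now \eqref{eq:II} yields $L_j\le Cj\log\log j$. A last application of \eqref{eq:I} gives
$n_j(0)\le C\log\log j$. \qed

\subsection{Creating a cut time}

Fix $T$, and let $j>2T+10$ be large. Let $G_j$ be the event that $\om$ has no cut time at or after $T$, and that the
bound of Proposition \ref{prop:few} holds at $j$. By that proposition, it suffices to show that $\nu(G_j)\to0$.

Let $\om\in G_j$ and $K=C\log\log j$. For a suitable $C$, there are at least $j/4$ indices $i\in[j/2,j)$ such that at most $K$ of the
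contacts counted by $N_j(q_0)$ have a time in block $i$ or block $i+1$. For each such $i$, we construct a SAW $\eta$ with
a cut time near $x_i$.

\emph{The construction.} Let $\alpha=\om[0,\tau_i]$ and $\beta=\om[\tau_i,\oo)$. Let $V$ be the set of vertices of either
walk that are within distance $r_1$ of the other, and let $Y=V^{r_1}$. Then $|Y|\le CK$. Each point of $Y$ is within distance $2r_1$ of both
$\alpha$ and $\beta$. Hence
\begin{equation}\label{eq:far}
Y\text{ is at distance at least }r/2\text{ from }\om[0,\tau_{i-1}]\text{ and from }\om[\tau_{i+1},\oo).
\end{equation}

Let $\LL$ be the union of the axis-parallel lattice lines through the points of $h\ZZ^d$, and let
$\LL'=\LL+\xi$ where $\xi=(h/2,\dots,h/2)$. Since $d\ge3$, these two grids are at distance at least $h/2$ from one another. Let
$[x]\in h\ZZ^d$ be obtained from $x$ by rounding each coordinate down.

Consider a maximal run $y_1,\dots,y_k$ of $\alpha$ in $V$, preceded by $y_0$ and followed by $y_{k+1}$. Replace it by a
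walk that goes by a geodesic from $y_0$ to $[y_0]$, then along $\LL$ through $[y_1],\dots,[y_{k+1}]$, and then by a
geodesic to $y_{k+1}$. The last run is treated likewise, but stops at $g:=[x_i]$. Call the resulting walk $\alpha'$. Define
$\beta'$ from $\beta$ in the same way, using $\LL'$ and the points $[y]+\xi$, so that $\beta'$ starts at $g+\xi$.

Join $g$ to $g+\xi$ by a coordinatewise monotone path that passes through $g+\xi/2$ and there takes the steps
$e_2,e_1,e_2$. Deletion of this $e_1$-step leaves two paths $\gamma_1$, $\gamma_2$.

All new vertices are within distance $2dh$ of $V$. A vertex of $\alpha'$ that is not on $\LL$ is within distance $dh$ of
$\alpha\setminus V$, and is therefore further than $h$ from $\beta'\cup\gamma_1\cup\gamma_2$. The same holds with the roles
of $\alpha$ and $\beta$ exchanged. It follows that $\alpha'$ is at distance at least $h/5$ from $\gamma_2\cup\beta'$, and that $\beta'$ is at distance
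at least $h/5$ from $\alpha'\cup\gamma_1$.

Repair $\alpha'\gamma_1$ and $\gamma_2\beta'$ separately. Their multiple points lie on $\alpha'$ and $\beta'$ respectively,
within distance $2dh$ of $V$. Since $h/5>2R+3$, the repaired walks are disjoint, and are adjacent only across the deleted step. On
restoring that step we obtain a SAW $\eta$ that agrees with $\om$ off $Y$, and has a cut time $u$ with
$|\eta_u-x_i|\le r_1$. Moreover, $Y$ is contained in the set
\[
Y'=\eta[0,u]^{3r_1}\cap\eta[u+1,\oo)^{3r_1}.
\]
Each point of $Y'$ is within distance $3r_1$ of $Y$ or of one of the $K$ contacts, so $|Y'|\le CK$.

\emph{Counting pre-images.} By \eqref{eq:far}, $\eta$ begins with $\om[0,\tau_{i-1}]$ and ends with
$\om[\tau_{i+1},\oo)$, and a cut time of $\eta$ in either part is also a cut time of $\om$. Let $v$ and $v'$ be the first
and last cut times of $\eta$ at or after $T$. Then $\tau_{i-1}<v\le u\le v'<\oo$, and every vertex of $\eta[v,v']$ lies
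either in $Y$ or in block $i$ or $i+1$ of $\om$.

List the pairs $(s,t)$ with $s<v\le t\le v'$ and $|\eta_s-\eta_t|\le2r$, in increasing order of $s$. The list depends only on
$\eta$, and it contains $(\rho_i,u)$. A listed pair with $s\le\tau_{i-1}$ either has $\eta_t\in Y$, or corresponds to one of the $K$
contacts. Thus $(\rho_i,u)$ is among the first $CK$ pairs.

Given $\eta$, there are consequently at most $CK$ choices for $u$. Each determines $Y'$, and leaves at most $C^K$ choices for
$(\om,i)$. By \eqref{eq:mt},
\[
\tfrac14j\,\nu(G_j)\le C^K\le(\log j)^{C'},
\]
and so $\nu(G_j)\to0$. The proof of Theorem \ref{thm:cut} is complete. \qed

\section{Proof of Lemma \ref{lem:rep}}\label{sec:pfrep}

In this section, the \emph{level} of $x\in\ZZ^d$ is $\sum_i(|x_i+\frac12|-\frac12)$. The \emph{diamond} of size $L$ is the
set of vertices with level at most $L$. It is a disjoint union of $2^d$ reflected copies of
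$\{x\in\NN^d:|x|\le L\}$, where $0\in\NN$. The vertices at level $L$ form its \emph{surface}, and the others its \emph{interior}.

Suppose we are given a family of walks, called \emph{pieces}, some of whose ends lie at distinct vertices of the surface. These
ends are called \emph{tokens}. Certain pieces are \emph{ordinary}, and both their ends are tokens. The remaining tokens are
\emph{special}, and there are at most six of them.

We may \emph{advance} a token along unused interior vertices. We may also \emph{join} two ordinary tokens, by advancing one onto the other, provided
that they belong to different pieces. The two tokens then disappear, and their pieces become one ordinary piece. At the start, all
interior vertices are regarded as unused.

\begin{lemma}\label{lem:step}
There exists $L_0=L_0(d)\ge2$ such that the following holds for $2\le m\le d$ and $\ell>L_0$. Write
$\Delta_\ell=\{x\in\NN^m:|x|=\ell\}$. If there are tokens at distinct points of $\Delta_\ell$, and $\Delta_{\ell-1}$ is unused, then
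each token may be advanced by one step into $\Delta_{\ell-1}$, with joins, so that the surviving tokens are at distinct points.
\end{lemma}

\begin{proof}
Fix a prime $p>20d$, and let $f(x)=\sum_i ix_i$ modulo $p$. Choose a residue $a$ different from each $f(\ell e_i)$, and not within $m$ of
$f(x)$ for any special token $x$. Let $J=\{x\in\Delta_\ell:f(x)=a\}$. Each point of $J$ has at least two neighbours in $\Delta_{\ell-1}$. It
shares none of them with another point of $J$ or with a special token.

It suffices to match $\Delta_\ell\setminus J$ into $\Delta_{\ell-1}$ along edges. Indeed, advance the tokens outside $J$ by this matching, and then
treat those in $J$ in turn. Each of the latter has either an unused neighbour in $\Delta_{\ell-1}$, or two neighbours carrying ordinary tokens. In the second case it
may be joined to one of the two.

By Hall's theorem, it is enough that each point of $\Delta_\ell\setminus J$ send unit mass to its neighbours in such a way that no
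$y\in\Delta_{\ell-1}$ receives more than $1$. For $i<j$, consider a line of $\Delta_\ell$ parallel to $e_i-e_j$, with $x_i+x_j\ge p$. Every $p$th
point of this line is in $J$. Consecutive points have a common neighbour in $\Delta_{\ell-1}$, which we think of as lying between them.
Define \emph{scheme} $ij$ as follows.
\begin{itemize}
\item A point $k$ places after a point of $J$, and before the next, sends $1-k/p$ backwards and $k/p$ forwards.
\item A point outside the extreme points of $J$ on the line sends $1$ in the direction of $J$.
\end{itemize}
Call $y$ \emph{slack} for this scheme if it lies between two points of $J$. A slack $y$ receives $1-1/p$. Any other $y$ receives $1$, from a single point.

Let $x$ use scheme $ij$ with weight $\lambda_{ij}(x)$, where these weights have sum $1$ and are proportional to
$\max\{x_i+x_j-\ell/m,0\}$. They change by $O(1/\ell)$ between neighbouring points. Therefore $y$ receives less than $1$, for large
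$\ell$, whenever it is slack for a scheme with $\lambda_{ij}(y)\ge m^{-2}$.

If the two largest coordinates of $y$ are at least $p$, then $y$ is slack for the corresponding scheme, and this scheme has the greatest weight. Otherwise,
exactly one coordinate $y_i$ is at least $p$. Only schemes involving $i$ are then used near $y$, and each has weight at least $m^{-2}$. If $y$
is slack for none of them, it receives mass from $y+e_i$ only, and hence receives at most $1$.
\end{proof}

\begin{lemma}\label{lem:link}
Let $L$ be sufficiently large. The tokens may be advanced and joined so that the survivors can afterwards be connected in pairs, according to any
prescribed perfect matching, by disjoint paths through unused interior vertices.
\end{lemma}

\begin{proof}
Let $H=3L_0$ and $\kappa=\lfloor L/4\rfloor$. The \emph{plate} is the union of the $2^d$ reflected copies of
$[0,\kappa)^2\times[0,H)^{d-2}$. We work in each orthant $\NN^d$ separately. Its part of the surface is partitioned by the following translated
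orthants, which are disjoint within the diamond and avoid the plate.
\begin{itemize}
\item For $3\le k\le d$ and fixed $x_{k+1},\dots,x_d<H$, take $\{x_k\ge H\}$, a copy of $\NN^k$.
\item For fixed $x_3,\dots,x_d<H$, take the two quadrants $\{x_1\ge b\}$ and $\{x_2>L'-b\}$, where $L'=L-x_3-\dots-x_d$ and
$b=\lceil L'/2\rceil$.
\end{itemize}
In each of these, apply Lemma \ref{lem:step} repeatedly, until its tokens are at distance $L_0$ from its apex. The total number $M$ of surviving
tokens is bounded independently of $L$.

Each survivor has an \emph{exit path} of unused vertices. In an orthant of the first kind, decrease $x_k$ to $H-L_0-1+x_1$, and then increase
$x_1$ to $\lfloor\kappa/4\rfloor$. In a quadrant, decrease $x_1$ (respectively, $x_2$) to $\kappa':=\lfloor\kappa/2\rfloor$. These paths are disjoint, and each
has at least $\kappa/8$ vertices in the plate.

Define \emph{targets} $y_i=(\kappa'+i,\kappa',0,\dots,0)$ for $1\le i\le M$, and give each an exit path of length $\lceil\kappa/8\rceil$ in direction $-e_2$. Reserve
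the part of the plate with $\kappa'<x_1,x_2\le\kappa'+M$. Any perfect matching of the targets can be realized there: for the $k$th pair, take $k$ steps
$e_2$ and one step $e_3$ from both targets, and join the two ends parallel to $e_1$.

It remains to connect the tokens to the targets, in some order, by $M$ disjoint paths within the exit paths and the unreserved part of the plate. By Menger's
theorem, we need only show that no set $S$ of fewer than $M$ vertices separates them. Project the plate onto its first two coordinates. At most $2M$ rows and $2M$
columns meet the projection of $S$ or of the reserved part. The vertices lying over the other rows and columns form a connected set, which contains all but
$4M^2(2H)^{d-2}$ vertices of the plate. Some exit path of a token, and some exit path of a target, avoid $S$. For large $L$, both meet this connected set.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:rep}]
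We describe first an operation on a single translate of the diamond, whose interior is visited by the walk and which is far from the marked vertices.

Delete the visits to the interior, and discard any remaining piece that consists of a single vertex. Declare ordinary the pieces having no marked vertex. The other pieces have at
most six ends on the surface. Partition the surface into cells, each having at least eight vertices and diameter at most a constant depending only on $d$. (Take, for
example, the Voronoi cells of a maximal $40$-separated subset.)

In a cell with no multiple point, the ends lie at distinct vertices. In any other cell, connect ends of different ordinary pieces by geodesics until at most two ordinary ends remain. Then
prolong the at most eight remaining ends, by geodesics, to distinct vertices of the cell.

Now apply Lemma \ref{lem:link}. Connect the marked pieces in their original order and orientation, inserting the ordinary pieces between the first two. The result is a
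single walk, which still meets the diamond. There is a constant $\lambda=\lambda(d)$, independent of $L$, with two properties. First, the walk has changed only within distance $\lambda$ of the
diamond. Secondly, each of its multiple points is either an old multiple point outside the interior, or lies within distance $\lambda$ of an old multiple point on the surface.

Let $M_0=(10d)^d$, and let $L\ge2M_0\lambda$ be a large multiple of $2d$. Consider the translates of the diamond by $(L/2d)\ZZ^d$. Every vertex has level at most $L/4$ in one of
them. Modulo $5L\ZZ^d$ they fall into $M_0$ classes, and the translates in any one class are far apart. Take the classes in turn, and perform the above operation on each translate
whose interior currently contains a multiple point.

In each round, the set of multiple points spreads by at most $\lambda$. After the round for a given translate, that translate contains no multiple point with level less than
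$L-\lambda$. At the end, therefore, no translate contains a multiple point with level less than $L-M_0\lambda$. Since $L-M_0\lambda>L/4$, the final walk is self-avoiding.

Each translate operated upon is within distance $M_0\lambda$ of $Z$. In each round, every vertex of the old walk is within distance $3L$ of the new one. The lemma thus holds with $R=4M_0L$.
\end{proof}

\end{document}
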